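\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\wM}{\widehat{M}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\title{Topological entropy of Reeb flows on Anosov contact manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha_0$ be a contact form with Anosov Reeb flow on a closed connected manifold of any dimension. We prove that $h_{top}(f\alpha_0)\geq h_{top}(\alpha_0)/\max f$ for every smooth positive function $f$, with equality only when $f$ is constant. In particular, all smooth Reeb flows on an Anosov contact manifold have positive topological entropy. Alves proved this positivity in dimension three and conjectured it in higher dimensions. We assume nothing about fillings, contractible orbits or the fundamental group. The proof uses Morse theory on a space of closed polygons with stable and unstable sides in place of pseudoholomorphic curves.
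\end{abstract}

\section{Introduction}

In this paper we prove that a single Anosov Reeb flow gives a sharp lower bound for the topological entropy of all Reeb flows of the same contact structure. Alves \cite{A2} showed that if a contact 3-manifold carries an Anosov Reeb flow, then all its Reeb flows have positive entropy, and he conjectured the same in higher dimensions. We prove this conjecture, with the optimal constant and a description of the equality case.

The argument of \cite{A2} rests on two facts about 3-dimensional Anosov flows: their closed orbits are non-contractible, and they occupy exponentially many free homotopy classes \cite{BF}. To our knowledge neither fact is available for contact Anosov flows in higher dimensions, so a different method is needed. We fix notation and then state the results.

\subsection{Basic notions}

\subsubsection{Contact geometry and Reeb flows}

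Throughout, $M$ is a closed connected manifold of dimension $2n+1\geq 3$. Contact forms and Hamiltonians are $C^\infty$, and (co)homology is singular with coefficients in $\mathbb{Z}/2$. We write $h_{top}(\alpha)$ for the topological entropy of the Reeb flow of a contact form $\alpha$, and $A(\gamma)=\int_\gamma\alpha$ for the period of a closed Reeb orbit.

We fix a contact form $\alpha_0$ whose Reeb flow $\phi^t$ is Anosov. Its symplectization is $\wM=(0,\infty)\times M$ with the form $\lambda=r\alpha_0$, where $r$ is the first coordinate. A Hamiltonian $G:[0,1]\times\wM\to\R$ has the vector field defined by $i_{X_{G_t}}d\lambda=-dG_t$. The \textit{action} of a 1-periodic orbit $z$ is $\int z^*\lambda-\int_0^1G_t(z(t))\,dt$. The orbit is \textit{non-degenerate} if $1$ is not an eigenvalue of the linearized time-one map. Its free homotopy class is that of its projection to $M$.

We call $G$ \textit{admissible} if $G\geq0$, $G_t=0$ on $\{r\leq1\}$, and there is $R'>1$ such that each $G_t$ is constant on $\{r\geq R'\}$.

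\subsubsection{Dynamical systems}

Let $a_0>0$ be the smallest period of a closed orbit of $\phi$, and let $\Per(T)$ be the number of its simple closed orbits of period $<T$. We use the following classical results.

\begin{itemize}
\item[(A)] \textit{Invariant foliations} \cite{An,FH}. The stable and unstable bundles $E^s,E^u$ are continuous, complementary Lagrangian subbundles of $(\ker\alpha_0,d\alpha_0)$. They are tangent to $\phi$-invariant foliations. The leaves $W^s(x),W^u(x)$ are smooth complete copies of $\R^n$, and depend continuously on $x$ in the $C^\infty_{loc}$-topology. We fix a Riemannian metric and $\mu>0$ such that, for $t\geq0$, the maps $\phi^t$ and $\phi^{-t}$ contract the leafwise distances $d^s$ and $d^u$, respectively, by a factor $\leq e^{-\mu t}$.

\item[(B)] \textit{Closed orbits} \cite{Bo,PP}. We have $\lim_{T\to\infty}\frac1T\log\Per(T)=h_{top}(\alpha_0)>0$. The average of the invariant probability measures on the simple closed orbits of period $<T$ converges weakly, as $T\to\infty$, to a measure of full support. (The flow is mixing because it is a contact Anosov flow.)

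\item[(C)] \textit{Structural stability} \cite{An,FH}. Let $\phi_\epsilon$ be a smooth family of flows with $\phi_0=\phi$. For small $\epsilon$ these flows are Anosov, and there is a continuous family of homeomorphisms $k_\epsilon$ of $M$, with $k_0=id$, taking orbits of $\phi$ to orbits of $\phi_\epsilon$.

\item[(D)] \textit{Yomdin's theorem} \cite{Y}. If $\Phi$ is a $C^\infty$ diffeomorphism of a closed manifold and $L$ is a closed submanifold, then $\limsup_k\frac1k\log\mathrm{vol}\,\Phi^k(L)\leq h_{top}(\Phi)$.
\end{itemize}

\subsection{Main results}

Our tool is a lower bound for the number of periodic orbits of Hamiltonians on the symplectization.

\begin{theorem}\label{thm1}
Let $\alpha_0$ have Anosov Reeb flow, and let $G$ be an admissible Hamiltonian such that
\begin{equation}\label{large}
\int_0^1\min_{\{R\}\times M}G_t\,dt\geq RT
\end{equation}
for some $R>1$ and $T>0$. Let $\Lambda$ be a set of free homotopy classes. If the 1-periodic orbits of $G$ with class in $\Lambda$ and action $\geq a_0/4$ are all non-degenerate, then their number is at least the number of simple closed orbits of $\alpha_0$ with class in $\Lambda$ and period $<T$.
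\end{theorem}

From it we deduce the main result.

\begin{theorem}\label{thm2}
Let $\alpha_0$ be a contact form with Anosov Reeb flow on a closed connected manifold $M$. For every smooth $f:M\to(0,\infty)$,
\begin{equation}\label{main}
h_{top}(f\alpha_0)\geq\frac{h_{top}(\alpha_0)}{\max f}.
\end{equation}
Equality holds if and only if $f$ is constant.
\end{theorem}

Every contact form for $\ker\alpha_0$ is $\pm f\alpha_0$ with $f>0$, and the sign only reverses time. The conjecture of \cite{A2} follows.

\begin{corollary}\label{cor1}
If a closed connected contact manifold of any dimension admits an Anosov Reeb flow, then all its smooth Reeb flows have positive topological entropy.
\end{corollary}

Theorem \ref{thm1} also gives a quantitative form of the Weinstein conjecture for these manifolds.

\begin{corollary}\label{cor2}
For every simple closed orbit $\gamma$ of $\alpha_0$ and every smooth $f>0$, the form $f\alpha_0$ has a closed Reeb orbit freely homotopic to $\gamma$ with period at most $A(\gamma)\max f$.
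\end{corollary}

For transversely orientable flows in dimension three, \cite{A2} proves $h_{top}(f\alpha_0)\geq a/\max f$ for some $a>0$. The growth rate computed by Barthelm\'e and Fenley \cite{BF} allows one to take $a=h_{top}(\alpha_0)$ there, so what Theorem \ref{thm2} adds in dimension three is the equality case. The result of \cite{A2} also covers $C^2$ forms, whereas we need smoothness in order to use (D). The recent forcing theorems of \cite{CE,GHS} are also three-dimensional.

In higher dimensions, Macarini and Schlenk \cite{MS} proved positivity of entropy on spherizations of energy hyperbolic manifolds. Macarini and Paternain \cite{MP} showed that the right side of \eqref{main} bounds the growth rate of closed orbits of a non-degenerate $f\alpha_0$ from below, provided $M$ has a suitable filling. Orbit growth alone does not imply positive entropy. For Liouville fillable manifolds one can expect to reach \eqref{main} by combining their computation with the barcode estimate of Fender, Lee and Sohn \cite{FLS}. Theorem \ref{thm2} requires no filling. By the entropy collapse theorem of \cite{AASS}, there is no positive lower bound in terms of the volume of $f\alpha_0$.

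Several ideas in the proof come from earlier work. The statement of Theorem \ref{thm1} is modelled on results of Biran, Polterovich and Salamon \cite{BPS} for cotangent bundles. Our action functional is a version of Chaperon's broken geodesics \cite{Ch}. The area estimate for small stable--unstable quadrilaterals goes back to Katok and Burns \cite{KB} and to Liverani \cite{Li}. The passage from fixed points to volume growth is the tomograph argument of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}, used for Reeb flows in \cite{FLS}.

The new ingredient is to let a broken trajectory jump \textit{arbitrarily far} along the invariant foliations of $\phi$. The flow $\phi$ preserves $\alpha_0$ and turns a long jump into a short one, so long jumps create no critical points.

\medskip
\textbf{Structure of the paper:} Section \ref{sec2} defines the space of chains and its action. Section \ref{sec3} bounds its homology from above by the number of periodic orbits of $G$. Section \ref{sec4} bounds it from below and proves Theorem \ref{thm1}. Theorem \ref{thm2} and Corollary \ref{cor2} are proved in Section \ref{sec5}.

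\section{Chains of stable and unstable segments}\label{sec2}

\subsection{Quadrilaterals}

Let $\cR^s=\{(x,y):y\in W^s(x)\}$. We give it the usual metrizable topology, in which a sequence converges if it converges in $M\times M$ and $d^s$ is bounded along it. The function $d^s$ is continuous and proper on $\cR^s$. The space $\cR^u$ is defined likewise.

We will use two consequences of Taylor's formula. First, the integral of a smooth 1-form $\beta$ over a loop of length $O(\delta)$ in a compact set is $O(\delta^2)$. Second, suppose that in a chart centred at a point $x$ of the loop and magnified by $1/\delta$, the loop is uniformly $o(1)$-close to a polygon of bounded length. Then the integral is $\delta^2$ times the $d\beta_x$-area of that polygon, up to $o(\delta^2)$.

\begin{lemma}\label{quad}
For small $\rho>0$ there is a continuous map which assigns to each $(x,y)\in\cR^s$ with $d^s(x,y)\geq\rho$ and each $\vartheta\in[0,1]$ a pair of distinct points $(x_\vartheta,y_\vartheta)\in\cR^s$ and a number $\Delta_\vartheta$, such that $(x_0,y_0,\Delta_0)=(x,y,0)$ and
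\begin{gather*}
x_\vartheta\in W^u(x),\qquad y_\vartheta\in W^u(\phi^{\Delta_\vartheta}y),\qquad \Delta_\vartheta=\vartheta\rho^2+o(\rho^2),\\
d^u(x,x_\vartheta)+d^u(\phi^{\Delta_\vartheta}y,y_\vartheta)\leq C\vartheta\rho+o(\rho).
\end{gather*}
The constant and the error terms, as $\rho\to0$, are uniform in $(x,y,\vartheta)$. The same holds with $s$ and $u$ exchanged.
\end{lemma}

\textit{Proof:} Suppose first that $d^s(x,y)=\rho$. Using the exponential maps of the leaves, write $y=\exp^s_xw$ with $|w|=\rho$. Let $v\in E^u_x$ be the shortest vector with $d\alpha_0(v,w)=-\rho^2$. Since $d\alpha_0$ pairs $E^u$ and $E^s$ non-degenerately, $|v|\leq C\rho$. Put $x_\vartheta=\exp^u_x(\vartheta v)$. By transversality there are a unique small $\Delta_\vartheta$ and a unique point $y_\vartheta\in W^s_{loc}(x_\vartheta)\cap W^u_{loc}(\phi^{\Delta_\vartheta}y)$.

Consider the loop $x,x_\vartheta,y_\vartheta,\phi^{\Delta_\vartheta}y,y,x$, made of four leafwise geodesics and one orbit arc. The integral of $\alpha_0$ over it is $-\Delta_\vartheta$. By uniform continuity of $E^s$ and $E^u$, after magnification by $1/\rho$ the loop is $o(1)$-close to the parallelogram spanned by $\vartheta v/\rho$ and $w/\rho$. This gives the distance estimate, shows that $x_\vartheta\neq y_\vartheta$, and yields $-\Delta_\vartheta=d\alpha_0(\vartheta v,w)+o(\rho^2)$.

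In general there is a unique $t\geq0$ with $d^s(\phi^tx,\phi^ty)=\rho$, and it is continuous in $(x,y)$. Apply the construction to $(\phi^tx,\phi^ty)$ and transport the result by $\phi^{-t}$. This preserves $\Delta_\vartheta$ and does not increase $d^u$. The exchanged statement is proved in the same way, with $t\leq0$. \qed

\subsection{Segments in the symplectization}

We give $\wM$ the product of the metric $(d\log r)^2$ and the metric of $M$. It has two uniformly transverse continuous Lagrangian foliations $\cF^s$ and $\cF^u$, with leaves
\[
(0,\infty)\times W^s(x)\qquad\text{and}\qquad\{r\}\times\bigcup_{t\in\R}W^u(\phi^tx).
\]
A \textit{segment} is a homotopy class, with fixed ends, of paths in a leaf. There are two kinds.
\begin{itemize}
\item An \textit{$s$-segment} goes from $(r,x)$ to $(r',y)$, where $(x,y)\in\cR^s$. We define its length as $|\log(r'/r)|+d^s(x,y)$. The integral of $\lambda$ over it is $0$.
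\item A \textit{$u$-segment} is given by a tuple $(r,x,\tau,y)$ with $(\phi^\tau x,y)\in\cR^u$, and goes from $(r,x)$ to $(r,y)$. We define its length as $|\tau|+d^u(\phi^\tau x,y)$. The integral of $\lambda$ over it is $r\tau$.
\end{itemize}
In both cases we call the first summand the \textit{central length}. The spaces of segments inherit their topology from $\cR^s$ and $\cR^u$. A segment can be prolonged at either end by a short path in its leaf, and this operation is continuous. The length of a short segment is uniformly comparable to the distance between its endpoints.

Uniform transversality gives the following \textit{closing operation}. Let $\psi$ be a diffeomorphism of $\wM$ sufficiently $C^1$-close to the identity, and let $d(\psi(z),w)$ be small. Then there is a unique point $z'$ with
\begin{equation}\label{close}
z'\in\cF^s_{loc}(z),\qquad\psi(z')\in\cF^u_{loc}(w).
\end{equation}
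It is continuous in $(z,w)$, and $d(z,z')\leq C\,d(\psi(z),w)$. Thus an $s$-segment ending at $z$ and a $u$-segment starting at $w$ can be prolonged so as to end at $z'$ and start at $\psi(z')$.

\subsection{Chains and their action}

Let $G$ be admissible. Put $\Omega=[1,R']\times M$, and let $\nu(z)$ be the distance from $z$ to $\Omega$. Fix a large integer $N$ and let $I_i=[\frac{i-1}N,\frac iN]$. Let $\psi_i$ be the map given by the flow of $G$ over $I_i$, and let $F_i(z)$ be the integral of $\lambda-G\,dt$ along the corresponding trajectory from $z$ to $\psi_i(z)$. Then
\begin{equation}\label{exact}
\psi_i^*\lambda=\lambda+dF_i.
\end{equation}
Outside $\Omega$ we have $\psi_i=id$, and $F_i$ is locally constant and $\leq0$. We take $N$ so large that the closing operation applies to every $\psi_i$.

A \textit{chain} $c$ is a cyclic sequence of segments $(\sigma_i^s,\sigma_i^u)_{i\in\mathbb{Z}/N}$ such that, if $z_i$ denotes the end of the $s$-segment $\sigma_i^s$, then the $u$-segment $\sigma^u_i$ starts at $\psi_i(z_i)$ and ends at the start of $\sigma^s_{i+1}$. The endpoints of the segments are its \textit{vertices}. Its \textit{action} is
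\[
\cS(c)=\sum_i\Big(F_i(z_i)+\int_{\sigma_i^u}\lambda\Big).
\]
This is a continuous function on the metrizable space $\cC$ of chains. We write $\cC^t=\{\cS<t\}$.

A chain is \textit{critical} if all its segments have length zero. Critical chains correspond to 1-periodic orbits of $G$, with the same action. Their actions are the \textit{critical values}.

Every chain determines a free homotopy class, which is locally constant on $\cC$. For the proof of Theorem \ref{thm1} we keep only the chains with class in $\Lambda$, and do not indicate this in the notation.

\section{A Morse inequality for the action}\label{sec3}

The foliations are in general not differentiable, so $\cS$ has no gradient flow. We replace it by a small step which lowers $\cS$, up to a controlled error.

\begin{lemma}\label{descent}
There are constants $K,\eta>0$ such that the following holds for all small $\rho>0$. Put $\ell=\eta\rho^2$, and let $\cN_\rho$ be the set of chains which have a vertex with $\nu\leq2$ and whose segments all have length $\leq K\rho$. There is a homotopy $D_\theta:\cC\to\cC$, $\theta\in[0,1]$, with $D_0=id$, such that:
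\begin{itemize}
\item[(i)] $D_\theta$ moves each vertex by at most $\rho$;
\item[(ii)] $\cS(D_\theta c)\leq\cS(c)+\ell$ for all $c$ and $\theta$;
\item[(iii)] $\cS(D_1c)\leq\cS(c)-3\ell$ if $\cS(c)\geq a_0/4$ and $c\notin\cN_\rho$.
\end{itemize}
\end{lemma}

\textit{Proof:} The constants $C$ below may depend on $G$ and $N$, but not on $\eta$ or $\rho$. We take $\eta$ small, and then $\rho$ small depending on $\eta$.

\step{1} Moving one segment.

Call a segment \textit{movable} if it has length $\geq3\rho$ and $\nu\leq5$ at its start. Let $\beta\in[0,1]$ be a continuous function of the central length, equal to $1$ on $[0,\rho]$ and to $0$ on $[2\rho,\infty)$. Where $\beta>0$, the second summand of the length is $\geq\rho$, so Lemma \ref{quad} applies. Where $\beta=0$ we use only $\vartheta=0$, which changes nothing. Where $\beta=1$, the number $t$ below is understood to be $0$. Let $\theta\in[0,1]$.

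For a movable $s$-segment from $(r,x)$ to $(r',y)$, put
\[
\vartheta=4\theta\beta\eta/r',\qquad t=4\theta(1-\beta)\ell/(r'-r).
\]
Replace it by the segment from $(r,\phi^tx_\vartheta)$ to $(r',\phi^ty_\vartheta)$. The two endpoints slide in leaves of $\cF^u$, along short paths on which $\lambda$ has integrals $rt$ and $r'(t+\Delta_\vartheta)$. The difference of these integrals is
\begin{equation}\label{smove}
(r-r')t-r'\Delta_\vartheta=-4\theta\ell+o(\rho^2).
\end{equation}

For a movable $u$-segment $(r,x,\tau,y)$, put
\[
\vartheta=4\theta\beta\eta/r,\qquad t=-4\theta(1-\beta)\ell/\tau.
\]
Let $(x_\vartheta,y_\vartheta,\Delta_\vartheta)$ be given by Lemma \ref{quad} for the pair $(\phi^\tau x,y)\in\cR^u$. Replace the segment by
\begin{equation}\label{unew}
(r+t,\ \phi^{-\tau}x_\vartheta,\ \tau-\Delta_\vartheta,\ \phi^{-\Delta_\vartheta}y_\vartheta).
\end{equation}
The endpoints slide in leaves of $\cF^s$, and the integral of $\lambda$ over the segment changes by
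\begin{equation}\label{umove}
t\tau-(r+t)\Delta_\vartheta=-4\theta\ell+o(\rho^2).
\end{equation}

In both cases $r$ lies in a fixed compact subset of $(0,\infty)$. If $\beta<1$, the central length exceeds $\rho$, so $|t|\leq C\eta\rho$. If $\beta>0$, then $|\log(r'/r)|\leq 2\rho$, respectively $|\tau|\leq2\rho$. Hence the estimates are uniform, and the endpoints move by at most $C\eta\rho$.

\step{2} Repairing the chain.

Suppose that the moved segment belongs to a chain. At its junction of type $\sigma^u_{j},\sigma^s_{j+1}$, we prolong the neighbouring segment along the path on which the endpoint slid. At its junction of type $\sigma_i^s,\sigma_i^u$, we apply the closing operation for $\psi_i$. If $\psi_i=id$ near this junction, that is again a prolongation of the neighbour, and $\cS$ changes exactly by \eqref{smove} or \eqref{umove}.

Otherwise the junction lies in a fixed compact set. We claim that the additional change of $\cS$ is the integral of $\lambda$ over a loop of length $\leq C\eta\rho$. Let $z$ and $z'$ be the old and new values of $z_i$.
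\begin{itemize}
\item Suppose that the end of $\sigma^s_i$ slid from $z$ to $\tilde z$ along a path $p$. The term $-\int_p\lambda$ in \eqref{smove} is replaced by $F_i(z')-F_i(z)+\int_{p'}\lambda$, where $p'$ runs in $\cF^u$ from $\psi_i(z')$ to $\psi_i(z)$. By \eqref{exact} this equals $\int_{\psi_i^{-1}p'}\lambda$. The loop consists of $p$, a path in $\cF^s$ from $\tilde z$ to $z'$, and $\psi_i^{-1}p'$.
\item Suppose that the start of $\sigma^u_i$ slid from $\psi_i(z)$ to $\tilde w$. The additional term is $F_i(z')-F_i(z)+\int_{p'}\lambda$, where $p'$ runs in $\cF^u$ from $\psi_i(z')$ to $\tilde w$. By \eqref{exact}, $F_i(z')-F_i(z)=\int_{\psi_ip''}\lambda$, where $p''$ runs in $\cF^s$ from $z$ to $z'$. The loop consists of $\psi_ip''$, $p'$, and a path in $\cF^s$ from $\tilde w$ to $\psi_i(z)$.
\end{itemize}
So the additional change is at most $C\eta^2\rho^2$ in absolute value.

We have obtained a \textit{move of strength $\theta$}. It is continuous in the chain and in $\theta$, and it is the identity for $\theta=0$. It displaces vertices by at most $C\eta\rho$, and it changes $\cS$ by $-4\theta\ell$ up to an error of at most $C\eta\ell$.

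\step{3} Chains far from $\Omega$.

Suppose that $\nu\geq1$ at all vertices and $\cS(c)\geq a_0/8$. Since $F_i(z_i)\leq0$, the number $I=\sum_i\int_{\sigma_i^u}\lambda$ is at least $a_0/8$. Multiply all $r$-coordinates by $1-4\theta\ell/I$. This lowers $\cS$ by exactly $4\theta\ell$ and displaces vertices by $O(\ell)$. So it is one more move with the properties above.

\step{4} Composing the moves.

Fix $\eta$ with $(2N+1)C\eta\leq1$. Choose $K$ so that, for small $\rho$, a segment of length $\geq K\rho/2$ keeps length $\geq3\rho$ during any continuous deformation in which its endpoints stay within $\rho$ of their initial positions. Any large $K$ will do. Indeed, otherwise the length would take both values $K\rho/2$ and $3\rho$, while the distance between the endpoints varies by at most $4\rho$.

Choose continuous functions $b_0,\dots,b_{2N}:\cC\to[0,1]$ as follows.
\begin{itemize}
\item $b_0=1$ if $\cS\geq a_0/4$ and $\nu\geq2$ at all vertices. Also, $b_0=0$ if $\cS\leq a_0/8$ or $\nu\leq1$ at some vertex.
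\item For $j\geq1$, $b_j=1$ if the $j$-th segment has length $\geq K\rho$ and $\nu\leq3$ at its start. Also, $b_j=0$ if it has length $\leq K\rho/2$ or $\nu\geq4$ at its start.
\end{itemize}
To define $D_\theta c$, apply the move of Step 3 with strength $\theta b_0(c)$, and then move the $2N$ segments in turn with strengths $\theta b_j(c)$. The total displacement of a vertex is at most $\rho$. By the choice of $K$, if $c\in\mathrm{supp}\,b_j$ then the $j$-th segment is still movable when its turn comes. Thus $D_\theta$ is well defined and continuous. The errors add up to at most $\ell$. This proves (i) and (ii), and it proves (iii) whenever some $b_j(c)=1$.

Let $\cS(c)\geq a_0/4$ and $c\notin\cN_\rho$. If no vertex has $\nu\leq2$, then $b_0(c)=1$. Otherwise, start at such a vertex and follow the chain to the first segment of length $>K\rho$. The maps $\psi_i$ preserve $\nu$, so $\nu\leq2+2NK\rho\leq3$ at the start of this segment. The corresponding $b_j(c)$ equals $1$. \qed

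\begin{lemma}\label{local}
Let $c^0$ be a critical chain whose periodic orbit is non-degenerate. The points $(z_1,\dots,z_N)$ form a chart of $\cC$ near $c^0$. There are smooth coordinates $\zeta=(\zeta_+,\zeta_-)$ on $\wM^N$, centred at $(z_1^0,\dots,z_N^0)$, in which
\[
\cS=\cS(c^0)+|\zeta_+|^2-|\zeta_-|^2+o(|\zeta|^2).
\]
\end{lemma}

\textit{Proof:} By transversality, there is exactly one way to join $\psi_i(z_i)$ to a nearby point $z_{i+1}$ by a short $u$-segment followed by a short $s$-segment. This gives the chart.

Choose Darboux coordinates $(q,p)$ centred at each $z_i^0$, such that $T\cF^s=\{dq=0\}$ and $T\cF^u=\{dp=0\}$ at the origin. Write $z_i=(q_i,p_i)$ and $\psi_i(z_i)=(Q_i,P_i)$. Define a smooth function $\widetilde\cS$ in the same way as $\cS$, but integrate $\lambda$ over the broken line
\[
(Q_i,P_i),\quad(q_{i+1},P_i),\quad(q_{i+1},p_{i+1})
\]
instead of the two segments. After magnification by the inverse of the distance $\delta$ from $(z_i)$ to $(z_i^0)$, the two paths are $o(1)$-close. Therefore $\cS=\widetilde\cS+o(\delta^2)$.

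In each chart $\lambda-p\,dq$ is exact, and the contributions of the primitives cancel in the cyclic sum. Using \eqref{exact} we obtain
\begin{align*}
d\widetilde\cS&=\sum_i\big(P_i\,dQ_i-p_i\,dq_i+d(P_i(q_{i+1}-Q_i))\big)\\
&=\sum_i\big((q_{i+1}-Q_i)\,dP_i+(P_i-p_{i+1})\,dq_{i+1}\big).
\end{align*}
Since $D\psi_i(T\cF^s)$ is transverse to $T\cF^u$, the functions $(q_i,P_i)_i$ are local coordinates. So the origin is a critical point of $\widetilde\cS$, and the kernel of its Hessian consists of the tuples $(\xi_i)$ with $\xi_{i+1}=D\psi_i\xi_i$ for all $i\in\mathbb{Z}/N$. This kernel is zero by non-degeneracy. Diagonalizing the Hessian gives the coordinates $\zeta$. \qed

\begin{proposition}\label{upper}
Suppose that the critical chains of action $\geq a_0/4$ are non-degenerate. Then there are finitely many of them, and their number is at least $\dim H_*(\cC,\cC^a)$ for every $a>a_0/4$ which is not a critical value.
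\end{proposition}

\textit{Proof:} Orbits of positive action lie in the compact set $\Omega$, which gives finiteness. For small $\rho$ the sets $\cN_\rho$ are compact. They decrease as $\rho\to0$, and their intersection consists of critical chains.

\step{1} If $t_0>a_0/4$ and $[t_0,t_1]$ contains no critical value, then $H_*(\cC^{t_1},\cC^{t_0})=0$.

Take a relative singular cycle. For small $\epsilon>0$ it lies in $\{\cS\leq t_1-\epsilon\}$, its boundary lies in $\{\cS\leq t_0-2\epsilon\}$, and $[t_0-2\epsilon,t_1]$ is a subset of $(a_0/4,\infty)$ without critical values. Choose $\rho$ so that $\ell<\epsilon/2$ and $\cN_\rho$ is disjoint from $\cS^{-1}[t_0-2\epsilon,t_1]$.

Let $\beta:\R\to[0,1]$ be continuous, equal to $0$ below $t_0-2\epsilon$ and to $1$ above $t_0-\epsilon$. Put $D'_\theta(c)=D_{\theta\beta(\cS(c))}(c)$. This homotopy fixes the boundary of the cycle. For $t\leq t_1$, Lemma \ref{descent} gives
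\[
D'_1\{\cS\leq t\}\subset\{\cS\leq\max(t-3\ell,\ t_0-\epsilon+\ell)\}.
\]
Hence finitely many iterations take the cycle into $\cC^{t_0}$. By (ii), it stays in $\cC^{t_1}$ throughout.

\step{2} Crossing a critical value $s>a_0/4$.

Suppose that $m$ critical chains have action $s$. By Step 1, inclusions identify the groups $H_*(\cC^{s+\epsilon},\cC^{s-\epsilon'})$ for all small $\epsilon,\epsilon'>0$. We show that their dimension is at most $m$. It suffices to show that, for small $\rho$, the inclusion
\[
j:(\cC^{s+\ell},\cC^{s-3\ell})\to(\cC^{s+4\ell},\cC^{s-\ell})
\]
has rank at most $m$ in homology.

For small $\rho$, a chain $c\in\cN_\rho$ with $|\cS(c)-s|\leq3\ell$ lies in one of the $m$ charts of Lemma \ref{local}, arbitrarily close to its centre. It satisfies $d(\psi_i(z_i),z_{i+1})\leq C\rho$ for all $i$, so non-degeneracy gives $|\zeta|\leq C\rho$. By (i), there is a constant $K'>2\sqrt\eta$, independent of $\rho$, such that $D_1c$ lies in the union $U$ of the $m$ disjoint boxes $\{|\zeta_+|<K'\rho,\ |\zeta_-|<K'\rho\}$.

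Put $A=\cC^{s-2\ell}$ and $B=\cC^{s+2\ell}$. By (ii), $j$ is homotopic to $D_1$ as a map of pairs. By (ii), (iii) and the previous paragraph, $D_1$ takes values in $(A\cup(B\cap U),A)$. By excision, this pair has the homology of $(B\cap U,A\cap U)$.

Let $\mathfrak q=|\zeta_+|^2-|\zeta_-|^2$. For small $\rho$ we have $|\cS-s-\mathfrak q|<\ell/2$ on $U$. So the inclusion of $(B\cap U,A\cap U)$ in the target of $j$ factors through
\[
\big(U\cap\{\mathfrak q<3\ell\},\ U\cap\{\mathfrak q<-3\ell/2\}\big).
\]
Shrinking $\zeta_+$ to zero retracts this pair onto $m$ balls, each taken relative to an outer shell (which is empty if the ball is a point). Its homology has dimension $m$, as required.

\step{3} Conclusion.

By the exact sequences of triples, $\dim H_*(\cC^t,\cC^a)$ is at most the number of critical chains of action $>a$ for all large $t$. The group $H_*(\cC,\cC^a)$ is the direct limit of these groups. \qed

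\section{Homology classes from the closed orbits of the Anosov flow}\label{sec4}

A \textit{polygon} is a cyclic sequence $\pi=(x_i,\tau_i,y_i)_{i\in\mathbb{Z}/N}$ with $(\phi^{\tau_i}x_i,y_i)\in\cR^u$ and $(y_i,x_{i+1})\in\cR^s$. Let $\cP$ be the space of polygons, topologized by means of $\cR^u$ and $\cR^s$, and put $\tau(\pi)=\sum\tau_i$. The flow $\phi$ acts on $\cP$ and preserves $\tau$. As before, we keep only polygons and closed orbits with class in $\Lambda$.

Given $e\in\R^N$ with $\sum e_i=0$, put $t_1=0$ and $t_{i+1}=t_i+e_i$. The \textit{shift} of $\pi$ by $e$ is the polygon
\[
\pi+e=(\phi^{t_i}x_i,\ \tau_i+e_i,\ \phi^{t_{i+1}}y_i)_i .
\]

\begin{lemma}\label{discs}
To each simple closed orbit $\gamma$ of $\phi$ with $A(\gamma)<T$ one can assign
\begin{itemize}
\item a closed, shift-invariant set $Y_\gamma\subset\cP$ on which $\tau=A(\gamma)$,
\item a class $u_\gamma\in H^{nN}(\cP,\cP\setminus Y_\gamma)$,
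\item a continuous map $\Gamma_\gamma$ from the closed $nN$-disc $\mathbb D$ to $\{\tau<T\}$, with $\tau<0$ on $\Gamma_\gamma(\partial\mathbb D)$,
\end{itemize}
in such a way that $\langle u_{\gamma'},\Gamma_\gamma\rangle$ is $1$ for $\gamma'=\gamma$ and $0$ otherwise.
\end{lemma}

\textit{Proof:}

\step{1} The cohomology classes.

Let $Y$ be the closed set of polygons with $y_i=\phi^{\tau_i}x_i$ for all $i$. If $\pi\in Y$ and $\tau(\pi)>0$, then $\phi^{\tau(\pi)}$ is a contraction of the complete leaf $W^s(x_1)$. It has a unique fixed point $o(\pi)$ there. The distance $d^s(x_1,o(\pi))$ is locally bounded, so $o$ is continuous by uniqueness. There are only finitely many closed orbits of bounded period. Hence
\[
Y_\gamma=\{\pi\in Y:\tau(\pi)=A(\gamma),\ o(\pi)\in\gamma\}
\]
is open and closed in $Y$. It is shift-invariant, because shifts preserve $Y$, $\tau$ and $x_1$.

Near $Y$, the vectors $(\exp^u_{\phi^{\tau_i}x_i})^{-1}(y_i)$ form a continuous section $v$ of the rank $nN$ bundle $\bigoplus_iE^u_{\phi^{\tau_i}x_i}$. Its zero set is $Y$. Restrict $v$ to an open neighbourhood of $Y_\gamma$ which contains no other zeros. The pull-back of the mod 2 Thom class defines $u_\gamma$, by excision.

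\step{2} A small disc.

Choose points $x_i^0\in\gamma$ with $x^0_{i+1}=\phi^{A(\gamma)/N}x^0_i$. Any choice of $x_i\in W^u(x_i^0)$ gives a polygon, with $\tau_i=A(\gamma)/N$ and $y_i=x_{i+1}$. On this $nN$-dimensional family $\tau=A(\gamma)$, and $v$ is smooth near its zero $(x_i^0)$. The derivative there is
\[
(\xi_i)\mapsto(\xi_{i+1}-D\phi^{A(\gamma)/N}\xi_i).
\]
It is invertible, because $D\phi^{A(\gamma)}$ expands $E^u$. So a small disc in this family meets $Y$ only at its centre, which lies in $Y_\gamma$, and it has the required pairings.

\step{3} Lowering the boundary.

It remains to deform the boundary sphere of this disc into $\{\tau<0\}$ within $\{\tau<T\}\setminus Y$. Attaching the track of the deformation to the disc then gives $\Gamma_\gamma$, with the same pairings.

Put $d_i=d^u(\phi^{\tau_i}x_i,y_i)$. Fix $\rho<1$ so small that $N$ times the error in the formula for $\Delta_\vartheta$ in Lemma \ref{quad} is less than $\min(\rho^2/2,\,T-A(\gamma))$. We deform a compact family in $\cP\setminus Y$ in two stages.

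First apply $\phi^t$, with $t$ increasing until $\max_id_i\geq1$ on the whole family. This preserves $\tau$ and $\cP\setminus Y$.

Then, for every $i$, change $(x_i,\tau_i,y_i)$ as in the last three entries of \eqref{unew}. Here $\vartheta$ increases from $0$ to $\beta(d_i)$, where $\beta\in[0,1]$ is continuous, $\beta=0$ on $[0,\rho]$, and $\beta=1$ on $[1,\infty)$. The points $x_i,y_i$ stay in their strong stable leaves, so the result is a polygon. It stays outside $Y$, because the pairs given by Lemma \ref{quad} consist of distinct points. During this stage $\tau$ increases by less than $T-A(\gamma)$, and at its end $\tau$ has decreased by at least $\rho^2/2$.

The new family is again compact in $\cP\setminus Y$. Finitely many repetitions, with the same $\rho$, complete the deformation. \qed

\begin{proposition}\label{lower}
Assume \eqref{large}. If $N$ is large and $a\in[a_0/2,3a_0/4]$, then $\dim H_*(\cC,\cC^a)$ is at least the number of simple closed orbits of $\phi$ with class in $\Lambda$ and period $<T$.
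\end{proposition}

\textit{Proof:}

\step{1} A simpler functional.

Put $Z=(0,\infty)^N\times\cP$. A point $((r_i),\pi)\in Z$ determines $u$-segments $(r_i,x_i,\tau_i,y_i)$ and $s$-segments from $(r_i,y_i)$ to $(r_{i+1},x_{i+1})$. Apply \eqref{close} with $\psi=\psi_i$ and $z=w=(r_i,x_i)$ for every $i$. This produces a chain. For large $N$ the resulting map $Z\to\cC$ is a homeomorphism: its inverse is the closing operation for $\psi=id$, by uniqueness in \eqref{close}. We identify $Z$ with $\cC$.

At each junction, the two prolongations and the trajectory from $z'$ to $\psi_i(z')$ form a loop of length $O(1/N)$. This loop is constant if $(r_i,x_i)\notin\Omega$. It follows that $\cS=\cS_0+O(1/N)$ uniformly on $Z$, where
\[
\cS_0=\sum_ir_i\tau_i-\sum_i\int_{I_i}G_t(r_i,x_i)\,dt .
\]
Fix $N$ with $|\cS-\cS_0|<a_0/4$.

\step{2} Cocycles.

Let $\mathbf 1=(1,\dots,1)$ and $U_\gamma=\{\mathbf 1\}\times Y_\gamma$. On $U_\gamma$ we have $\cS_0=A(\gamma)\geq a_0$, so $U_\gamma$ is disjoint from $\cC^a$. The product of the generator of $H^N((0,\infty)^N,(0,\infty)^N\setminus\{\mathbf 1\})$ with $u_\gamma$ is a class in $H^*(Z,Z\setminus U_\gamma)$. It restricts to a class $\hat u_\gamma\in H^*(\cC,\cC^a)$.

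\step{3} Cycles.

Put $\epsilon=a_0/8$ and choose $r_0\in(0,1)$ with $r_0T\leq\epsilon$. Let $\mathbb B=\{e\in\R^N:\sum e_i=0,\ |e|\leq\delta\}$. Here $\delta\in(0,r_0)$ is so small that
\[
\int_0^1\min_{|r-R|\leq\delta}G_t\,dt\geq RT-\epsilon,\qquad\Big|\sum_ie_i\tau_i(\pi)\Big|\leq\epsilon
\]
for all $e\in\mathbb B$ and $\pi\in\Gamma_\gamma(\mathbb D)$. With $b=RT/\delta^2$, define
\[
\widehat\Gamma_\gamma:[r_0,R]\times\mathbb B\times\mathbb D\to Z,\qquad(\bar r,e,w)\mapsto\big(\bar r\mathbf 1+e,\ \Gamma_\gamma(w)+(-be)\big).
\]
At such a point
\[
\sum_ir_i\tau_i\leq\bar r\,\tau(\Gamma_\gamma(w))-b|e|^2+\epsilon .
\]
Since $G\geq0$, this gives $\cS_0\leq2\epsilon$ on each of the faces $|e|=\delta$, $w\in\partial\mathbb D$ and $\bar r=r_0$. On the face $\bar r=R$ it gives $\cS_0\leq RT+\epsilon-(RT-\epsilon)=2\epsilon$. Hence $\cS<a_0/2$ on the whole boundary, and $\widehat\Gamma_\gamma$ is a cycle of $(\cC,\cC^a)$.

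\step{4} The pairing.

Decrease $b$ to $0$. Since $Y_{\gamma'}$ is shift-invariant, the preimage of $U_{\gamma'}$ does not change, so the boundary never meets $U_{\gamma'}$. For $b=0$ the map is the product of $\Gamma_\gamma$ with an embedding of $[r_0,R]\times\mathbb B$ as a neighbourhood of $\mathbf 1$. Therefore $\langle\hat u_{\gamma'},\widehat\Gamma_\gamma\rangle=\langle u_{\gamma'},\Gamma_\gamma\rangle$. By Lemma \ref{discs}, the classes $[\widehat\Gamma_\gamma]$ are linearly independent. \qed

\medskip
\textit{Proof of Theorem \ref{thm1}:} Take $N$ as in Proposition \ref{lower}. By the finiteness in Proposition \ref{upper}, some $a\in[a_0/2,3a_0/4]$ is not a critical value. Compare the two bounds for $\dim H_*(\cC,\cC^a)$. \qed

\section{The lower bound for $h_{top}$ and the equality case}\label{sec5}

\textit{Proof of Theorem \ref{thm2}:} Put $\alpha=f\alpha_0$. For a constant $c>0$ we have $h_{top}(c\alpha)=h_{top}(\alpha)/c$. So equality holds in \eqref{main} for constant $f$, and we may assume that $\max f=1$.

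\step{1} A Hamiltonian for the Reeb flow.

The flow of $H=r/f$ preserves each level set of $H$, and on each level it projects to the Reeb flow of $\alpha$. Note that $H\geq r$.

Fix $\epsilon\in(0,1)$. Choose a smooth function $g$ which vanishes on $(0,2/\min f]$, such that $g'$ has compact support, $0\leq g'\leq1$, and $g(R)\geq(1-\epsilon)R$ for some $R>1$. The Hamiltonian $g(H)$ is admissible, and it is at least $(1-\epsilon)R$ on $\{R\}\times M$.

Its time-one map $\Phi$ is the identity outside the compact invariant set $\Omega_0=H^{-1}(\mathrm{supp}\,g')\subset\{r\geq2\}$. By gluing the ends of a large region $\{|\log r|\leq L\}$, we can also regard $\Phi$ as a diffeomorphism of $S^1\times M$. An ergodic measure of $\Phi$ is carried by a fixed point or by a level $\{H=c\}$. On such a level $\Phi$ is the time $g'(c)$ map of the Reeb flow. By the variational principle,
\begin{equation}\label{entropyPhi}
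h_{top}(\Phi)\leq h_{top}(\alpha).
\end{equation}

\step{2} A family of perturbations.

Let $O$ be an open neighbourhood of $\Omega_0$ with compact closure in $\{r>1\}$. Choose smooth functions $J_1,\dots,J_d\geq0$, compactly supported in $\{r>1\}$, whose differentials span the cotangent space at each point of $\overline O$. For $v$ in a cube $V=(0,\delta)^d$, let $\chi_v$ be the time-one map of $J_v=\sum v_jJ_j$. We take $\delta$ so small that:
\begin{itemize}
\item $\Theta(v,z)=(z,\chi_v^{-1}(z))$ is a submersion near $\overline V\times\overline O$;
\item $|\lambda(X_{J_v})-J_v|<a_0/4$ for all $v\in V$.
\end{itemize}

For an integer $k\geq1$, the map $\chi_v\circ\Phi^k$ is generated by
\[
G_t=\beta_1(t)\,k\,g(H)+\beta_2(t)J_v,
\]
where $\beta_1,\beta_2\geq0$ have integral one and are supported in $(0,\frac12)$ and $(\frac12,1)$, respectively. This Hamiltonian is admissible and satisfies \eqref{large} with $T=(1-\epsilon)k$. A fixed point outside $\Omega_0$ has action $<a_0/4$. Indeed, the first half of its orbit is constant and contributes $-kg(H)\leq0$, and the second half contributes less than $a_0/4$.

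Apply Theorem \ref{thm1} with $\Lambda$ the set of all classes. It shows that if the fixed points of $\chi_v\circ\Phi^k$ in $O$ are non-degenerate, then there are at least $\Per((1-\epsilon)k)$ of them.

\step{3} Volume growth.

Let $\Sigma_k\subset V\times O$ be the preimage of the graph of $\Phi^k$ under $\Theta$. It is a smooth $d$-dimensional manifold. Its fibre over $v\in V$ is the set of fixed points of $\chi_v\circ\Phi^k$ in $O$. These are all non-degenerate exactly when $v$ is a regular value of the projection $\Sigma_k\to V$. Sard's theorem and the area formula give
\[
\mathrm{vol}(V)\,\Per((1-\epsilon)k)\leq\mathrm{vol}(\Sigma_k)\leq C\,\mathrm{vol}(\mathrm{graph}\,\Phi^k|_O).
\]
The constant $C$ does not depend on $k$, because $\overline V\times\overline O$ is covered by finitely many relatively compact charts in which $\Theta$ is a linear projection.

The graph of $\Phi^k$ is the image of the diagonal under $(id\times\Phi)^k$. Hence (B), (D) and \eqref{entropyPhi} yield
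\[
(1-\epsilon)h_{top}(\alpha_0)\leq h_{top}(id\times\Phi)=h_{top}(\Phi)\leq h_{top}(\alpha).
\]
Letting $\epsilon\to0$ proves \eqref{main}.

\step{4} The equality case.

Suppose that $f$ is not constant. Put $f_\epsilon=1-\epsilon(1-f)$ and $\alpha_\epsilon=f_\epsilon\alpha_0$. For small $\epsilon>0$ the Reeb flow of $\alpha_\epsilon$ is Anosov, and $f\leq f_\epsilon$. Applying \eqref{main} with $\alpha_\epsilon$ in place of $\alpha_0$ gives $h_{top}(\alpha)\geq h_{top}(\alpha_\epsilon)$. So it suffices to show that $h_{top}(\alpha_\epsilon)>h_{top}(\alpha_0)$.

Let $k_\epsilon$ be given by (C). For a simple closed orbit $\gamma$ of $\phi$, the orbits $\gamma_\epsilon=k_\epsilon(\gamma)$ are hyperbolic, and therefore depend smoothly on $\epsilon$. Since $\gamma_\epsilon$ is tangent to $\ker d\alpha_\epsilon$,
\begin{equation}\label{variation}
\frac{d}{d\epsilon}A(\gamma_\epsilon)=-\int_{\gamma_\epsilon}(1-f)\alpha_0 .
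\end{equation}
The form $(1-f)\alpha_0$ is non-negative along $\gamma_\epsilon$.

Choose a non-empty open set $B\subset M$ and $\delta>0$ such that $1-f$ has a positive lower bound on the $2\delta$-neighbourhood of $B$. Choose $t_1\in(0,a_0)$ so that orbit arcs of $\phi$ of duration $t_1$ have diameter $<\delta$. The distance between the endpoints of such an arc has a positive lower bound. Since $k_\epsilon\to id$ uniformly, there is $c>0$ with the following property for all small $\epsilon$: if such an arc starts in $B$, then its image under $k_\epsilon$ contributes at least $c$ to the integral in \eqref{variation}.

By (B), there is $\kappa>0$ such that, for large $T$, at least $\kappa\Per(T)$ of the simple orbits of period $<T$ spend a fraction $\geq\kappa$ of their time in $B$. On such an orbit $\gamma$, take a maximal family of disjoint arcs of duration $t_1$ starting in $B$. Every visit to $B$ is within time $t_1$ of one of the starting points. So the family has at least $\kappa A(\gamma)/(2t_1)$ members. With $c'=c\kappa/(2t_1)$, integration of \eqref{variation} gives
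\[
A(\gamma_\epsilon)\leq(1-c'\epsilon)A(\gamma).
\]
Thus $\alpha_\epsilon$ has at least $\kappa\Per(T)$ simple closed orbits of period $<(1-c'\epsilon)T$. Applying (B) to $\alpha_\epsilon$, we get
\[
h_{top}(\alpha_\epsilon)\geq\frac{h_{top}(\alpha_0)}{1-c'\epsilon}>h_{top}(\alpha_0).
\]
This proves the theorem. \qed

\medskip
\textit{Proof of Corollary \ref{cor2}:} Assume that $\max f=1$, and take $\epsilon$, $H$ and $g$ as in Step 1 above. Choose a real number $k$ with $(1-\epsilon)k>A(\gamma)$. Apply Theorem \ref{thm1} to $G=kg(H)$ and $\Lambda=\{[\gamma]\}$. It shows that $G$ has a 1-periodic orbit of action $\geq a_0/4$ in this class: otherwise the hypothesis would hold vacuously and the conclusion would fail.

Constant orbits have action $\leq0$. So this orbit projects to a closed Reeb orbit of $f\alpha_0$ with period in $(0,k]$. Let $\epsilon\to0$ and $k\to A(\gamma)$. The periods of $f\alpha_0$ are bounded away from zero, so the Arzel\`a--Ascoli theorem gives a closed orbit in the class of $\gamma$ with period $\leq A(\gamma)$. \qed

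\end{document}
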